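\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\OI}{\mathcal{O}_\infty}
\newcommand{\OT}{\mathcal{O}_2}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\medskip\noindent{\em Proof:}\ }
\newcommand{\QED}{\ \rule{1.5mm}{3mm}\par\medskip}
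\title{A Classification Theorem for $\OI$-Stable C$^*$-Algebras\\ and Their Symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Kirchberg--Phillips theorem to all equivariantly $\OI$-stable actions of second countable locally compact groups on separable $C^*$-algebras. Neither simplicity nor nuclearity is assumed. The invariant is equivariant $KK$-theory with a weak containment condition on the Kasparov bimodules.

For amenable actions on nuclear algebras we identify this invariant with the usual ones. Amenable isometrically shift-absorbing actions on separable nuclear $C^*$-algebras, with arbitrary ideal structure, are classified by ideal-related equivariant $KK$-theory. For discrete groups, isometric shift-absorption follows from $\OI$-stability of the algebra and an outerness condition. Amenable outer actions of unitary tensor categories on Kirchberg algebras, in particular all outer actions of unitary fusion categories, are classified by equivariant $KK$-theory.
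\end{abstract}

\section{Introduction}

The Kirchberg--Phillips theorem (\cite{Ph}, Theorem 4.2.1; \cite{Kr}) lifts every $KK$-equivalence between stable Kirchberg algebras to an isomorphism. We prove such a theorem for algebras which need not be simple, nuclear, or even exact, and which carry an action of a second countable locally compact group $G$.

Call equivariant correspondences $H$ from $A$ to $B$ and $H'$ from $B$ to $A$ {\em weakly inverse} if both of their tensor products are weakly equivalent to the identity correspondences. Let $KK^G_H(A,B)$ be Kasparov's group, formed using only bimodules weakly contained in $H$. Suppose that $A$ and $B$ are separable and stable, that the actions are equivariantly $\OI$-stable, and that $H$ and $H'$ are weakly inverse. We show that every element of $KK^G_H(A,B)$ with an inverse in $KK^G_{H'}(B,A)$ is the class of a cocycle conjugacy (Theorem 3.2.3). Every cocycle conjugacy arises in this way. Some restriction on the bimodules is unavoidable, by Theorem 4.3.8 of \cite{Ph}.

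In the amenable setting the restriction can be identified, and the method gives three theorems in terms of standard invariants.

(1) For amenable isometrically shift-absorbing actions of $G$ on separable stable nuclear $C^*$-algebras, every ideal-related $KK^G$-equivalence lifts to a cocycle conjugacy (Theorem 4.1.3). The primitive ideal space, and the action on it, are arbitrary.

(2) If $G$ is discrete, the same holds for amenable actions on separable stable nuclear $\OI$-stable algebras such that each $g\neq1$ acts properly outerly on each quotient by a $g$-invariant ideal (Theorem 4.2.2). No absorption property of the action is assumed.

(3) For amenable outer actions of a unitary tensor category $\cC$ on stable Kirchberg algebras, every $KK^{\cC}$-equivalence lifts to a cocycle conjugacy (Theorem 4.3.4). All actions of an amenable category are amenable. Thus this covers fusion categories, and anomalous actions of countable amenable groups.

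Each theorem also has a unital form. We do not address the Universal Coefficient Theorem, and (3) is proved only for simple algebras.

The Kirchberg--Phillips theorem has previously been extended to nonsimple nuclear algebras by Kirchberg \cite{Kr} and Gabe \cite{Ga2}, and to group actions on Kirchberg algebras by Gabe and Szab\'o \cite{GS}. Their stable classification theorems are the cases of (1) in which the group, respectively the primitive ideal space, has one point. Pagliero and Szab\'o \cite{PS} proved the equivariantly $\OT$-stable case of (1), in which the $KK$-groups vanish. The invariant in (3) was constructed by Arano, Kitamura, and Kubota \cite{AKK} with classification in view. Work in that direction includes a stable uniqueness theorem \cite{GKN}, the classification of anomalous Rokhlin actions of finite groups \cite{GPS}, and the study of approximation properties in \cite{QAP}. For group actions on stably finite simple algebras, see \cite{Gd}.

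Our proof reduces classification to Cuntz's description of $K_0$ by properly infinite projections. To $H$ we attach an asymptotic commutant $R(H)$, a variant of the localization algebras of \cite{DWW}. A weak inverse for $H$ produces a scaling element in $R(H)$, and hence, by the device of Blackadar and Cuntz \cite{BC}, a full projection. This step takes the place of the $\OT$-embedding theorem, and is the reason that exactness is not needed. An index map sends Kasparov cycles to $K_0(R(H))$, and full projections give homomorphisms by the reparametrization argument of Kirchberg and Phillips. The idea of restricting $KK$-theory by a cone of completely positive maps is Kirchberg's \cite{Kr}; an equivariant version appears in \cite{Sz}. Our use of the regular correspondence in Section 4 follows the averaging argument of \cite{GS}.

Section 1 sets up a framework containing both kinds of symmetry. Section 2 treats $R(H)$ and the index. In Section 3 we classify morphisms and prove the general theorem. Section 4 contains (1), (2), and (3).

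Algebras are separable, apart from those constructed as multiplier, path, or sequence algebras or as biduals. Hilbert modules are countably generated, tensor products of algebras are minimal, and $K$ is the algebra of compact operators. A {\em path} is a bounded norm continuous function on $[0,\infty)$, and $x\approx y$ means $\|x_t-y_t\|\to0$. Approximate identities are taken to be paths of positive contractions. We often use the following observation. If $c_s$ is bounded and tends strongly to $0$, and $k$ is a path of compact operators, then $\|c_{f(t)}k_t\|\to0$ for every continuous $f$ which grows fast enough. Indeed, each set $\{k_t:t\le n\}$ is norm compact. Countably many such conditions can be met at once. We call this {\em speeding up} $c$.

\section{Pairs, correspondences, and weak containment}

A symmetry of $A$ will be recorded by a larger algebra $\cA$. Homomorphisms are defined on the larger algebras, but may be conjugated only by elements of the smaller ones. The first subsection introduces weak containment in this setting, the second treats $\OI$-stability, and the third explains how actions fit in.

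\subsection{Weak containment}

The definitions here adapt the usual ones for correspondences; compare \cite{AH}.

\st{1.1.1 Definition.}
A {\em pair} $\bA=(A,\cA)$ is a $C^*$-algebra $\cA$ together with a $C^*$-subalgebra $A$ containing an approximate identity for $\cA$. It is {\em stable} if $A$ is stable. A {\em morphism} $\ph:\bA\to\bB$ is a homomorphism $\cA\to\cB$ with $\ph(A)\subset B$. Morphisms $\ph,\psi$ are {\em asymptotically unitarily equivalent} if there is a unitary path $u$ in the unitization $B^+$ with $u_t\ph(x)u_t^*\to\psi(x)$ for all $x\in\cA$. We put $\bA\ot D=(A\ot D,\cA\ot D)$, and regard a single algebra $A$ as the pair $(A,A)$.

\medskip
For a Hilbert $B$-module $E$, set $\wt E=E\ot_B\cB$. Then $E\subset\wt E$ and $\cL(E,Z)\subset\cL(\wt E,\wt Z)$ isometrically. Compact operators remain compact, and an approximate identity for $\cK(E)$ is one for $\cK(\wt E)$.

\st{1.1.2 Definition.}
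A {\em correspondence} from $\bA$ to $\bB$ is a Hilbert $B$-module $E$ with a nondegenerate representation $\cA\to\cL(\wt E)$ which sends $A$ into $\cL(E)$. We write $E^\infty$ for its countably infinite multiple. A morphism $\ph$ gives the correspondence $B_\ph=\overline{\ph(A)B}$; for $\ph=\id$ we write simply $B$.

\medskip
If $Y$ is a correspondence from $\bB$ to $\mathbf C$, then $E\ot Y=E\ot_BY$ is one from $\bA$ to $\mathbf C$, since $\wt{E\ot Y}=\wt E\ot_{\cB}\wt Y$. We have $B_\ph\ot C_\psi\cong C_{\psi\circ\ph}$.

\st{1.1.3 Definition.}
A {\em coefficient} of $E$ is a map $\cA\to M_k(\cB)$ of the form $x\mapsto(\ip{\xi_i}{x\xi_j})_{i,j}$, with $\xi_1,\dots,\xi_k\in E$. Write $E\sq Z$ if each coefficient of $E$ is a point-norm limit of coefficients of $Z$. We say that $E$ is {\em weakly contained} in $Z$, written $E\prec Z$, if $E\sq Z^\infty$. Write $E\sim Z$ if $E\prec Z\prec E$. Correspondences $H$ from $\bA$ to $\bB$ and $H'$ from $\bB$ to $\bA$ are {\em weakly inverse} if $H\ot H'\sim A$ and $H'\ot H\sim B$.

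\medskip
The relations $\sq$ and $\prec$ are transitive and respect countable direct sums. They respect tensor products in each variable, since $\ip{\xi\ot\eta}{x(\xi'\ot\eta')}=\ip{\eta}{\ip{\xi}{x\xi'}\eta'}$.

An {\em asymptotic embedding} of $E$ in $Z$ is a path of contractions $T_t\in\cK(E,Z)$ such that
\begin{equation}\label{emb}
\ip{T_t\xi}{xT_t\eta}\to\ip{\xi}{x\eta}\qquad(\xi,\eta\in E,\ x\in\cA).
\end{equation}

\st{1.1.4 Lemma.}
(1) We have $E\sq Z$ if and only if some sequence of compact contractions satisfies (\ref{emb}). It is enough that the coefficients can be approximated on a dense $A$-subbimodule of $\cA$ containing $A$.

(2) We have $E\prec Z$ if and only if $E$ has an asymptotic embedding in $Z^\infty$.

(3) Contractions satisfying (\ref{emb}) satisfy $T_t^*T_t\to1$ and $xT_t-T_tx\to0$ strongly on $\wt E$.

(4) If $T$ and $S$ are composable asymptotic embeddings, then so is $ST$ after speeding up $S$.

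\pf
(1) By the stabilization theorem there are $\xi_j\in E$ such that $e_k=\sum_{j\le k}\theta_{\xi_j,\xi_j}$ increases strongly to $1$. Fix $k$, a positive contraction $a\in A$, and a finite subset $\cF$ of the given bimodule. Choose $\eta_1,\dots,\eta_k\in Z$ whose coefficient is close to that of $\xi_1,\dots,\xi_k$ on $\{a^2\}\cup a\cF a$. Put $T=a\sum_j\theta_{\eta_j,\xi_j}$. Then $T^*T$ is close to $e_ka^2e_k$, and $T^*xT$ is close to $e_kaxae_k$ for $x\in\cF$. A slight rescaling makes $T$ a contraction. Letting $k$, $a$, and $\cF$ increase gives the sequence. The converse is clear.

(2) Place the terms $T_n$ of such a sequence in different summands of $(Z^\infty)^\infty$, and put $T_{n+s}=(1-s)^{1/2}T_n+s^{1/2}T_{n+1}$ for $s\in[0,1]$.

(3) Condition (\ref{emb}) extends to vectors of $\wt E$. For $\zeta\in\wt E$, put $\delta_t=(xT_t-T_tx)\zeta$. Expansion gives
\[
\ip{\delta_t}{\delta_t}+\ip{x\zeta}{(1-T_t^*T_t)x\zeta}\to0 .
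\]
Both terms are positive, so both tend to $0$. Now use nondegeneracy.

(4) By (3), we can arrange $T^*(S^*xS-x)T\approx0$ for all $x\in\cA$. \QED

By (1), our relations also respect external tensor products with correspondences between single algebras. Nuclearity will enter through the following known facts.

\st{1.1.5 Theorem.}
Let $D$ be nuclear.

(1) Given a set of states whose GNS representations are jointly faithful, $\id_D$ is a point-norm limit of finite sums
\begin{equation}\label{nuc}
a\mapsto\sum_k\sum_{i,j}\omega_k(y_{ki}^*ay_{kj})\,c_{ki}^*c_{kj},
\end{equation}
with $\omega_k$ in that set and $y_{kj},c_{kj}\in D$. In particular, $D\prec\cH\ot D$ if $D$ acts on the left through a faithful representation on $\cH$.

(2) If $Y$ is a correspondence from $D$ to $D$ with $IY\subset YI$ for every ideal $I$, then $Y\prec D$.

\pf
(1) Factor $\id_D$ approximately through $M_n$. A completely positive map $D\to M_n$ corresponds to a positive functional on $M_n(D)$, which is a weak* limit of sums of vector functionals from the given representations. A completely positive map $M_n\to D$ is a sum of maps $m\mapsto\sum m_{ij}c_i^*c_j$.

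(2) A coefficient $D\to M_k(D)$ is nuclear, and sends each positive $a$ into the ideal generated by $a\ot e_{11}$. By Theorem 3.3 of \cite{Ga1} (see also \cite{KR}), such a map is a point-norm limit of maps $a\mapsto\sum_lc_l^*(a\ot e_{11})c_l$. These are coefficients of $D^\infty$. \QED

\st{1.1.6 Example.}
Let $D$ be simple and nuclear, represented nondegenerately on $\cH$. The correspondences $P_A=A\ot D$ from $\bA$ to $\bA\ot D$, and $Q_A=A\ot\cH$ from $\bA\ot D$ to $\bA$, are weakly inverse. Indeed, $P_A\ot Q_A$ is a multiple of $A$, and $Q_A\ot P_A=A\ot(\cH\ot D)\sim A\ot D$.

\subsection{$\OI$-stable pairs}

The purpose of $\OI$-stability is to remove the infinite multiplicity from weak containment.

\st{1.2.1 Definition.}
A pair $\bB$ is {\em $\OI$-stable} if $B\oplus B\sq B$.

\medskip
Every pair $\bB\ot\OI$ is $\OI$-stable, since $\OI$ has approximately central pairs of isometries with orthogonal ranges. The property passes from $\bB$ to $\bB\ot D$.

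Let $F(\bB)$ be the algebra of bounded sequences in $B$ which asymptotically commute with $\cB$, modulo those which asymptotically annihilate $\cB$. It is unital.

\st{1.2.2 Lemma.}
If $\bB$ is $\OI$-stable and $Y\prec B$, then $Y$ has an asymptotic embedding in $B$.

\pf
By Lemma 1.1.4 we may take $Y=B^\infty$. Apply Lemma 1.1.4 (1) to $B\oplus B\sq B$, and multiply on the right by a slowly growing approximate identity. We get contractions $r_{1,n},r_{2,n}\in B$ with $r_{i,n}^*yr_{j,n}\to\delta_{ij}y$ for $y\in\cB$. By the computation for Lemma 1.1.4 (3), they define isometries in $F(\bB)$ with orthogonal ranges. So there is a unital homomorphism $\rho:\OI\to F(\bB)$.

Choose representing sequences $(\rho_n(c))_n$ for $c$ in a countable dense set containing the generators $s_j$. After passing to a subsequence, $[\rho_n(c),\rho_{n+1}(c')]\to0$ for all such $c,c'$. Then $\rho$ and its shift $\rho'$ commute, and define a unital homomorphism on $\OI\ot\OI$. The two factor embeddings of $\OI$ in $\OI\ot\OI$ are homotopic (\cite{Ph}, Proposition 2.1.11), so $\rho$ is homotopic to $\rho'$. For each $j$, lift the resulting arc from $\rho(s_j)$ to $\rho'(s_j)$ to a continuous arc of bounded sequences from $(\rho_n(s_j))_n$ to $(\rho_{n+1}(s_j))_n$. Use its $n$-th coordinate on $[n,n+1]$. This gives paths $s_j(t)$ in $B$ with
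\[
s_i(t)^*ys_j(t)\to\delta_{ij}y\qquad(y\in\cB).
\]

Let $b_t$ be an approximate identity for $B$. Let $c_j:[0,\infty)\to[0,1]$ be continuous and eventually $1$, with only finitely many nonzero on each bounded interval. If these all grow slowly enough, the row $T_t=(c_j(t)b_ts_j(t))_j$ satisfies $\limsup\|T_t\|\le1$. Then $T_t/\max(1,\|T_t\|)$ is an asymptotic embedding. \QED

\st{1.2.3 Lemma.}
Let $\bB$ be $\OI$-stable, let $Y\prec B$, and let $Z$ be a Hilbert $B$-module. There is a path of contractions $S_t\in\cK(Z\ot Y,Z)$ such that $S_t^*S_t\to1$ and $yS_t-S_t(y\ot1)\to0$ strongly, for every $y\in\cL(\wt Z)$.

\pf
Let $T$ be an asymptotic embedding of $Y$ in $B$, let $V\in\cL(Z,B^\infty)$ be an isometry, and let $k$ be an approximate identity for $K$. Regard $k_t\ot T_t$ as an element of $\cK(Y^\infty,B^\infty)$, and set $S_t=V^*(k_t\ot T_t)(V\ot1)$. Since $T_t(b\eta)-bT_t\eta\to0$, we have $S_t(\xi\ot\eta)-\xi\cdot T_t\eta\to0$ for $\xi\in Z$ and $\eta\in Y$. Hence
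\[
\lim_t\ip{S_t(\xi\ot\eta)}{yS_t(\xi'\ot\eta')}=\lim_t\ip{T_t\eta}{\ip{\xi}{y\xi'}T_t\eta'}=\ip{\eta}{\ip{\xi}{y\xi'}\eta'}.
\]
The proof of Lemma 1.1.4 (3) now applies. \QED

Stability lets us replace partial isometries by unitaries.

\st{1.2.4 Lemma.}
Let $\bB$ be stable, and let $v$ be a path of contractions in $B$. There is a unitary path $u$ in $B^+$ such that $uy\approx vy$ for every path $y$ in $\cB$ with $v^*vy\approx y$.

\pf
In any $C^*$-algebra, if $z^2=0$ and $z^*zy=y$, then $\exp(\frac\pi2(z-z^*))y=zy$. Indeed, $z-z^*$ sends $y$ to $zy$ and $zy$ to $-y$.

Speed up an approximate identity $h$ for $B$ so that $hv\approx v\approx vh$. Since $B\cong B\ot K$, the shift semigroup on $L^2[0,\infty)$ gives a strictly continuous family of isometries $S_t\in M(B)$ with $bS_tb'\to0$ for $b,b'\in B$. Speed it up so that $hSh\approx0$. The paths $z=Sh$ and $z'=vS^*$ satisfy $z^2\approx0\approx(z')^2$. For $y$ as in the statement,
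\[
z^*zy\approx y,\qquad zy\approx Sy,\qquad (z')^*z'Sy\approx Sy,\qquad z'Sy=vy .
\]
So we can take $u=\exp(\frac\pi2(z'-(z')^*))\exp(\frac\pi2(z-z^*))$. \QED

\subsection{The pair associated with an action}

From now on, $G$ is a second countable locally compact group, and $\cC$ is a unitary tensor category with simple unit and countably many irreducible objects up to isomorphism.

\st{1.3.1 Group actions.}
Let $\alpha$ be an action of $G$ on $A$. Identify $a\in A$ with the function $g\mapsto\mathrm{diag}(a,\alpha_g(a))$, and put
\[
\cA=A+C_0(G,M_2(A))\subset C_{\rm b}(G,M_2(A)).
\]
Let $E$ be an equivariant correspondence from $(A,\alpha)$ to $(B,\beta)$. Then $\wt E=E+C_0(G,M_2(E))$, where $\xi\in E$ is identified with $g\mapsto\mathrm{diag}(\xi,g\xi)$. An operator $T\in\cL(E)$ acts as $\mathrm{diag}(T,gTg^{-1})$, and we let $\cA$ act by matrix multiplication.

Thus $E\sq Z$ means that each finite family of functions $(a,g)\mapsto\ip{\xi_i}{a\cdot g\xi_j}$ can be approximated, uniformly on compact subsets of $A\times G$, using vectors of $Z$. Also, $T$ commutes with $\cA$ modulo compact operators exactly when, for each $a\in A$, the commutator $[T,a]$ is compact and $g\mapsto a(gTg^{-1}-T)$ is a continuous function into $\cK(E)$.

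\st{1.3.2 Actions of tensor categories.}
An action of $\cC$ on $A$ is a unitary tensor functor $x\mapsto\alpha_x$ to the correspondences from $A$ to $A$. Since $\alpha_x$ has a conjugate, $A$ acts on it by compact operators \cite{KPW}. An equivariant correspondence is a correspondence $E$ from $A$ to $B$ with bimodule unitaries $v_x:\alpha_x\ot E\to E\ot\beta_x$ which are natural in $x$ and satisfy $v_{x\ot y}=(v_x\ot1)(1\ot v_y)$; see \cite{AKK}. We suppress associators and tensorators.

With $x$ running through representatives of the irreducible objects, put
\[
\cA=A+\bigoplus_x\cK(A\oplus\alpha_x)\subset\prod_x\cK(A\oplus\alpha_x).
\]
The $x$-component of $\wt E$ is $\cK(B\oplus\beta_x,\,E\oplus(E\ot\beta_x))$. The algebra $\cK(A\oplus\alpha_x)$ acts on it through the unitary $1\oplus v_x:(A\oplus\alpha_x)\ot E\to E\oplus(E\ot\beta_x)$. Thus $\eta\in\alpha_x$ acts as $\xi\mapsto v_x(\eta\ot\xi)$, while $T\in\cL(E)$ acts as $\mathrm{diag}(T,T\ot1)$. Commutation with $\cA$ modulo compact operators is the condition imposed on Kasparov bimodules in \cite{AKK}.

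\medskip
Both constructions respect direct sums and tensor products. In both settings, a {\em cocycle conjugacy} is an isomorphism $\ph:A\to B$ together with an equivariant structure on $B_\ph$. For groups this structure has the form $g\cdot b=u_g\beta_g(b)$, for a strictly continuous cocycle $u$ with $\mathrm{Ad}(u_g)\circ\beta_g\circ\ph=\ph\circ\alpha_g$.

\st{1.3.3 Lemma.}
In either setting, a correspondence of pairs which is weakly contained in an equivariant correspondence comes from an equivariant correspondence.

\pf
Let $T$ be an asymptotic embedding of $E$ in an equivariant correspondence. It is asymptotically isometric and asymptotically $A$-linear.

For groups, apply $(xT_t-T_tx)\xi\to0$ with $x(g)=f(g)a\ot e_{12}$ and $f\in C_c(G)$. The $(1,2)$ entry shows that there is a continuous $\eta:G\to E$ with $a\cdot gT_t\xi-T_t\eta(g)\to0$ uniformly on compact sets. Since $gT_t(a\xi)\approx\alpha_g(a)gT_t\xi$ and $AE=E$, there is for each $g$ and $\xi$ a unique vector $g\xi\in E$ with $gT_t\xi\approx T_t(g\xi)$. The algebraic axioms for an equivariant correspondence pass to $E$. Moreover $\eta(g)=a\cdot g\xi$, which gives continuity. It also shows that $T$ satisfies (\ref{emb}) for the representation of $\cA$ defined by this action. That representation therefore equals the given one.

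For categories, the same argument with $\eta\in\alpha_x\subset\cA$ gives a unique vector $v_x^E(\eta\ot\xi)\in E\ot\beta_x$ such that
\[
(T_t\ot1)v_x^E(\eta\ot\xi)\approx v_x(\eta\ot T_t\xi).
\]
This extends to reducible $x$ by direct sums. The $v_x^E$ are isometric bimodule maps, and inherit naturality and multiplicativity. The conjugate equations give a right inverse for $v_x^E$ in terms of $v_{\bar x}^E$, so $v_x^E$ is unitary. The resulting representation agrees with the given one on $A$ and on each $\alpha_x$, and these generate $\cA$. \QED

\section{Kasparov cycles and the asymptotic commutant}

The first subsection constructs $R(H)$ and finds a full projection in it. The second defines an index map from Kasparov cycles to $K_0(R(H))$ and shows that it is injective.

\subsection{The algebra $R(H)$}

\st{2.1.1 Definition.}
Let $E$ and $Z$ be correspondences from $\bA$ to $\bB$. Consider the paths $v$ in $\cL(E,Z)$ such that $xv\approx vx$ for all $x\in\cA$. Call such a path {\em null} if $vx\approx0$ for all $x\in\cA$. Let $M(E,Z)$ be the quotient by the null paths, and let $R(E,Z)$ consist of the classes of paths of compact operators. Put $M(E)=M(E,E)$ and $R(E)=R(E,E)$.

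\medskip
These spaces form a $C^*$-category $M$ with an ideal $R$. Taking convex combinations, we can find an approximate identity for $\cK(E)$ which is quasicentral for $\cA$. It defines an element of $R(E)$, and continues to do so when sped up. For $E=B_\ph$ this element is the identity, so $R(B_\ph)=M(B_\ph)$.

\st{2.1.2 Lemma.}
(1) If $E\prec Z$, each positive $r\in R(E)$ has the form $v^*v$ with $v\in R(E,Z^\infty)$.

(2) Let $\bB$ be $\OI$-stable and let $Y\prec B$. Suppose $v\in R(E,Z\ot Y)$ and $e\in M(Z)$ satisfy $(e\ot1)v=v$. Then there is $w\in R(E,Z)$ with $w^*w=v^*v$ and $ew=w$.

\pf
For (1), take $v=Tr^{1/2}$, where $T$ is an asymptotic embedding of $E$ in $Z^\infty$, sped up using Lemma 1.1.4 (3).

For (2), choose representing paths, and take $S$ from Lemma 1.2.3. After speeding up $S$, we have
\[
(S^*S-1)v\approx0,\qquad (xS-Sx)v\approx0\quad(x\in\cA),\qquad (eS-S(e\ot1))v\approx0.
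\]
The last condition can be achieved because $\{e_t:t\le n\}$ is also norm compact. Put $w=Sv$. \QED

\st{2.1.3 Corollary.}
Let $\bB$ be $\OI$-stable.

(1) If $E\prec H$, each positive element of $R(E)$ has the form $v^*v$ with $v\in R(E,H)$. The inclusion $R(H)\to R(E\oplus H)$ induces an isomorphism on $K_0$.

(2) If $R(H)$ has a full projection, then every element of $K_0(R(H))$ is the class of a full projection in $R(H)$. Full projections with the same class are Murray--von Neumann equivalent.

\pf
For (1), combine the two parts of the lemma, with $Y=B^\infty$ and $e=1$. It follows that $R(H)$ is a full corner of $R(E\oplus H)$.

For (2), let $p\in R(H)$ be a projection. Apply Lemma 2.1.2 (2) with $E=H\oplus H$, $Y=B\oplus B$, $v=p\oplus p$, and $e=p$. This gives $p\oplus p\precsim p$. The assertion is now Cuntz's theorem on full properly infinite projections (\cite{Cu}; \cite{Ro}, Proposition 4.1.4). \QED

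The next proposition is the central step of the paper.

\st{2.1.4 Proposition.}
Let $\bB$ be $\OI$-stable, and let $H$ be a correspondence from $\bA$ to $\bB$. Suppose there is $H'$ with $A\prec H\ot H'$ and $H'\ot H\prec B$. Then $R(H)$ contains a full projection.

\pf
Since $R(A)$ is unital, Lemma 2.1.2 (1) gives an isometry $T\in R(A,H\ot(H')^\infty)$. It is represented by compact operators. We can therefore speed up a quasicentral approximate identity $e$ for $\cK(H)$ so that $(e\ot1)T=T$. Put $Y=(H')^\infty\ot H$. Then $Y\prec B$, and $T\ot1_H$ is an isometry in $M(H,H\ot Y)$.

Let $r\in R(H)$ be positive. Then $v=(T\ot1_H)r^{1/2}$ is in $R(H,H\ot Y)$, and satisfies $v^*v=r$ and $(e\ot1)v=v$. Lemma 2.1.2 (2), applied to $v\oplus v$ and $Y\oplus Y$, gives $w_1,w_2\in R(H)$ such that
\[
w_i^*w_j=\delta_{ij}r\qquad\mbox{and}\qquad ew_j=w_j .
\]
Since $e$ does not depend on $r$, it is full in $R(H)$.

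Now let $r$ be obtained by speeding up $e$ so that $re=e$. Then $rw_j=w_j$. Hence $u=w_1+(1-r)^{1/2}$ is an isometry in $M(H)$ with $u-1\in R(H)$, and $u^*w_2=0$. So $p=1-uu^*$ is a projection in $R(H)$ with $w_2^*pw_2=r$. The ideal generated by $p$ contains $re=e$, and thus $p$ is full. \QED

\subsection{The index}

In this subsection $\bB$ is $\OI$-stable and $H$ is a correspondence from $\bA$ to $\bB$.

\st{2.2.1 Definition.}
A {\em cycle} $(E_0,E_1,F)$ consists of two correspondences and an operator $F\in\cL(E_0,E_1)$ such that $xF-Fx$, $x(F^*F-1)$, and $x(FF^*-1)$ are compact for all $x\in\cA$. It is an {\em $H$-cycle} if $E_0,E_1\prec H$. A {\em homotopy} is a cycle from $\bA$ to $\bB\ot C[0,1]$ whose fibers are all $H$-cycles. Let $KK_H(\bA,\bB)$ be the set of homotopy classes of $H$-cycles. If $B_\ph\prec H$, write $[\ph]$ for the class of $(B_\ph,0,0)$.

\medskip
This is an abelian group under direct sum, and degenerate cycles represent $0$. Indeed, the usual homotopies proving these facts have as fibers only direct sums of the given modules, or zero.

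The modules in a homotopy are weakly contained in $H\ot C[0,1]$. To see this, note that vectors of $H^\infty$ which approximate a given coefficient at one point of $[0,1]$ also do so nearby. Multiply finitely many such families by the square roots of a partition of unity, and take the direct sum.

\st{2.2.2 Lemma.}
Evaluation at $0$ and at $1$ induce the same map $K_0(R(H\ot C[0,1]))\to K_0(R(H))$.

\pf
For a $C^*$-algebra $D$, let $R_D$ consist of the paths in $\cK(H)\ot D$ which asymptotically commute with $\cA\ot1$, modulo null paths. This is a functor of $D$. For separable $D$ it is $R(H\ot D)$. For nonseparable $D$ it is the direct limit over the separable subalgebras.

We have $R_{D\ot K}=R((H\ot D)^\infty)$ for separable $D$. So Corollary 2.1.3 (1) shows that the corner inclusion $D\to D\ot K$ induces an isomorphism $K_0(R_D)\to K_0(R_{D\ot K})$ for every $D$.

Let $\pi:D\to D/J$ have a splitting $\sigma$. Then $R_J\to R_D$ is injective, and $R_D\to R_{D/J}$ is split surjective. If $\pi(v)$ is null, then $v-\sigma(\pi(v))$ has values in $\cK(H)\ot J$ and has the same class as $v$. Thus $D\mapsto K_0(R_D)$ is split exact.

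By Higson's theorem (\cite{Hg}, Theorem 3.2.2), every stable split exact functor from $C^*$-algebras to abelian groups is homotopy invariant. \QED

We recall the excision picture of $K_0$ (\cite{Kb}, Chapter II). Let $R$ be an ideal in a unital $C^*$-algebra $M$, let $P_0,P_1\in M$ be projections, and let $w\in P_1MP_0$ be, modulo $R$, a partial isometry from $P_0$ to $P_1$. These data have a class in $K_0(R)$. It is natural and additive, depends only on $w$ modulo $R$, and equals $[P_0]-[P_1]$ if $P_0,P_1\in R$. It vanishes exactly when, for some $k$, the element $w\oplus1_k$ is congruent modulo $R$ to a partial isometry from $P_0\oplus1_k$ to $P_1\oplus1_k$.

Let $(E_0,E_1,F)$ be an $H$-cycle, and let $e,e'$ be quasicentral approximate identities for $\cK(E_0),\cK(E_1)$. The path $w=F(1-e)$ defines an element of $M(E_0,E_1)$, independent of $e$ modulo $R$. The paths $w^*w-1$ and $ww^*-1$ differ by paths of compact operators from the null paths $(F^*F-1)(1-e)$ and $(FF^*-1)(1-e')$. So $w$ is unitary modulo $R$, and we obtain
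\[
\ind(E_0,E_1,F)\in K_0(R(E_0\oplus E_1\oplus H))\cong K_0(R(H)).
\]

\st{2.2.3 Proposition.}
The index defines an injective homomorphism $KK_H(\bA,\bB)\to K_0(R(H))$.

\pf
Additivity is clear. A homotopy has an index in $K_0(R(H\ot C[0,1]))$, which evaluates to the indices of its ends. These agree by Lemma 2.2.2.

Suppose a cycle with class $\kappa$ has index $0$. Add a degenerate cycle $(Z,Z,1)$, with $Z$ a suitable finite multiple of $E_0\oplus E_1\oplus H$. We may then assume that there is a path $U$, with each $U_t-F$ compact, which defines a unitary in $M(E_0,E_1)$. Each $(E_0,E_1,U_t)$ represents $\kappa$. For $x\in\cA$, the compact operators $xU_t-U_tx$, $x(U_t^*U_t-1)$, and $x(U_tU_t^*-1)$ tend to $0$ in norm. Consequently
\[
\Big(E_0^\infty,\ E_1^\infty,\ \bigoplus_{n\ge0}U_{n+s}\Big),\qquad s\in[0,1],
\]
is a homotopy. Its value at $0$ is the direct sum of $(E_0,E_1,U_0)$ and its value at $1$. Hence $\kappa=0$. \QED

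\section{Theorems on morphisms and classification}

We first realize $KK_H$ by morphisms. An intertwining argument then gives the classification theorem.

\subsection{A description of $KK_H$}

The following result corresponds to Theorem 4.1.1 of \cite{Ph}.

\st{3.1.1 Theorem.}
Let $\bB$ be stable and $\OI$-stable, and let $H$ be a correspondence from $\bA$ to $\bB$ such that $R(H)$ has a full projection. Then $\ph\mapsto[\ph]$ is a bijection from the asymptotic unitary equivalence classes of morphisms with $B_\ph\sim H$ to $KK_H(\bA,\bB)$.

\pf
An asymptotic unitary equivalence gives a homotopy parametrized by $[0,\infty]$, so the map is well defined.

Let $B_\ph\sim H$. Corollary 2.1.3 (1) gives an isometry $v\in R(B_\ph,H)$. Put $p_\ph=vv^*$, so that $\ind[\ph]=[p_\ph]$. Every positive element of $R(H)$ has the form $w^*w=(vw)^*p_\ph(vw)$ with $w\in R(H,B_\ph)$. Thus $p_\ph$ is full.

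Suppose also $B_\psi\sim H$ and $[\ph]=[\psi]$. By Corollary 2.1.3 (2), $p_\ph$ and $p_\psi$ are equivalent. So $R(B_\ph,B_\psi)$ contains a unitary. Represent it by a path of contractions $v$ in $\cK(B_\ph,B_\psi)\subset B$. Then $v^*v\ph(x)\approx\ph(x)$ and $v\ph(x)v^*\approx\psi(x)$. Lemma 1.2.4 gives a unitary path $u$ with $u\ph(x)\approx v\ph(x)$, whence $u\ph(xy^*)u^*\approx\psi(xy^*)$ for $x,y\in\cA$. This proves injectivity.

Now let $\kappa\in KK_H(\bA,\bB)$. Choose a full projection $p\in R(H)$ with $[p]=\ind\kappa$, represented by positive contractions $p_t$. Since $B$ is stable, $H$ is a direct summand of the Hilbert module $B$. Thus $\cK(H)\subset B$ and $\cK(\wt H)\subset\cB$. The formula $\ph_t(x)=p_txp_t$ defines a contractive linear asymptotic morphism from $\cA$ to $\cB$ with $\ph_t(A)\subset B$.

Let $f$ be a homeomorphism of $[0,\infty)$. Composition with $f$ is an automorphism of $R(H)$, so $p\circ f$ is full. Lemma 2.2.2, applied to $p_{(1-s)t+sf(t)}$, shows that $[p\circ f]=[p]$. So these projections are equivalent. As above, Lemma 1.2.4 gives a unitary path $u$ in $B^+$ with
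\begin{equation}\label{rep}
u_t\ph_t(x)u_t^*\approx\ph_{f(t)}(x)\qquad(x\in\cA).
\end{equation}

We next use the argument of 1.3.6 and 1.3.7 of \cite{Ph}. Fix a finite $\cF\subset\cA$ and $\ep>0$. We claim that, for all large $a$ and all $b>a$, there is a continuous unitary function $u:[a,b]\to B^+$ with
\[
\|u_t\ph_t(x)u_t^*-\ph_a(x)\|<\ep\qquad(x\in\cF,\ t\in[a,b]).
\]
Otherwise this fails on disjoint intervals $[a_n,b_n]$ tending to infinity. Choose $f$ to map each $[a_n,b_n]$ onto an interval starting at $a_n$, so short that $\ph_t(x)$ varies there by less than $\ep/2$ for $x\in\cF$. Then (\ref{rep}) is a contradiction. Replacing $u_t$ by $u_a^*u_t$, at the cost of doubling $\ep$, we can also require $u_a=1$.

Take finite sets $\cF_n$ increasing to a dense subset of $\cA$. Choose $t_n\nearrow\infty$ and such functions $u^{(n)}$ on $[t_n,t_{n+1}]$ for $\cF_n$ and $2^{-n}$. Put $u_t=1$ for $t\le t_1$, and
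\[
u_t=u^{(1)}_{t_2}\cdots u^{(n-1)}_{t_n}u^{(n)}_t\qquad(t\in[t_n,t_{n+1}]).
\]
For $x\in\cF_n$, the function $u_t\ph_t(x)u_t^*$ stays within $2^{-n}$ of its initial value on $[t_n,t_{n+1}]$. So $\ph(x)=\lim_tu_t\ph_t(x)u_t^*$ exists for all $x\in\cA$, and $\ph$ is a morphism.

Let $a_t$ be an approximate identity for $A$, and put $w_t=p_tu_t^*\ph(a_t)\in\cK(B_\ph,H)$. Using $\ph_t(x)\approx p_tx\approx xp_t$, we get
\[
xw_t\approx\ph_t(x)u_t^*\approx w_t\ph(x),\qquad w_t^*w_t\ph(x)\approx\ph(x),\qquad xw_tw_t^*\approx xp_t.
\]
Thus $w$ is an asymptotic embedding, so $B_\ph\prec H$. It is also an isometry in $R(B_\ph,H)$ with $ww^*=p$. Therefore $\ind[\ph]=\ind\kappa$, and $[\ph]=\kappa$ by Proposition 2.2.3.

It remains to show $H\prec B_\ph$. Let $e$ be a quasicentral approximate identity for $\cK(H)$, and let $\delta>0$. Since $p$ is full, there are $c_1,\dots,c_n\in R(H)$ with $\|e-\sum c_i^*pc_i\|<\delta$. The column $z=(w^*c_i)_i\in R(H,B_\ph^n)$ then satisfies
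\[
\limsup_t\|\ip{z_t\xi}{xz_t\eta}-\ip{\xi}{x\eta}\|\le\delta\|x\|\|\xi\|\|\eta\|
\]
for $\xi,\eta\in H$ and $x\in\cA$. This gives the required weak containment. \QED

\subsection{The classification theorem}

The first lemma is a one-sided intertwining argument (compare \cite{Ro}, Proposition 2.3.5), with a parameter added to keep track of the $KK$-class.

\st{3.2.1 Lemma.}
Let $\ph:\bA\to\bB$ and $\psi:\bB\to\bA$ be morphisms whose two composites are asymptotically unitarily equivalent to the identities. Then there is a point-norm continuous family of morphisms $\ph^{(s)}$, for $s\in[0,\infty]$, such that $\ph^{(\infty)}=\ph$, such that $\ph^{(0)}$ is an isomorphism of pairs, and such that $B_{\ph^{(s)}}\prec B_\ph$ for all $s$.

\pf
Let $u_t\psi(\ph(x))u_t^*\to x$ and $v_t\ph(\psi(y))v_t^*\to y$. Extend $\ph$ to the unitizations, and set $w_t=v_t\ph(u_t)^*$. Then
\[
w_t\ph(x)w_t^*\approx v_t\ph(\psi(\ph(x)))v_t^*\approx\ph(x)
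\qquad\mbox{and}\qquad
w_t^*yw_t\approx\ph(u_t\psi(y)u_t^*).
\]
Let $(y_j)$ be a dense sequence in $\cB$ containing a dense sequence in $B$. We can inductively choose finite sets $\cF_n$ increasing to a dense subset of $\cA$, and numbers $t_n$, with the following two properties. First, $\|[w_t,\ph(x)]\|<2^{-n}$ for $x\in\cF_n$ and $t\ge t_n$. Second, with
\[
W_n(s)=w_{t_1+s}\cdots w_{t_n+s},
\]
there are $x_{jn}\in\cF_{n+1}$, for $j\le n$, such that $\|W_n(0)^*y_jW_n(0)-\ph(x_{jn})\|<2^{-n}$, and such that $x_{jn}\in A$ if $y_j\in B$.

By the first property, $\ph^{(s)}(x)=\lim_nW_n(s)\ph(x)W_n(s)^*$ exists uniformly in $s$. Hence it is continuous in $s$, and tends to $\ph(x)$ as $s\to\infty$. The formula shows that $B_{\ph^{(s)}}\prec B_\ph$. Since $\ph$ is isometric, so is $\ph^{(0)}$. Finally, $\|\ph^{(0)}(x_{jn})-y_j\|\le2^{-n+1}$, so $\ph^{(0)}(\cA)=\cB$ and $\ph^{(0)}(A)=B$. \QED

\st{3.2.2 Proposition.}
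Let $\bA$ and $\bB$ be stable and $\OI$-stable, and let $H,H'$ be weakly inverse.

(1) Any $\kappa\in KK_H(\bA,\bB)$ and $\lambda\in KK_{H'}(\bB,\bA)$ are represented by morphisms $\ph$ and $\psi$ with $B_\ph\sim H$ and $A_\psi\sim H'$.

(2) If these satisfy $[\psi\circ\ph]=[\id]$ in $KK_A(\bA,\bA)$ and $[\ph\circ\psi]=[\id]$ in $KK_B(\bB,\bB)$, then $\kappa$ is the class of an isomorphism.

\pf
Part (1) follows from Proposition 2.1.4 and Theorem 3.1.1. For (2), we have $A_{\psi\circ\ph}\sim H\ot H'\sim A$, and $R(A)$ is unital. So Theorem 3.1.1 shows that $\psi\circ\ph$ is asymptotically unitarily equivalent to the identity. The same holds for $\ph\circ\psi$. Apply Lemma 3.2.1. \QED

Suppose the pairs come from actions of $G$, and $H$ is equivariant. By 1.3.1 and Lemma 1.3.3, the $H$-cycles are exactly the equivariant Kasparov bimodules with nondegenerate left action which are weakly contained in $H$, and similarly for homotopies. (Averaging $F$ against a function in $C_c(G)$ makes $g\mapsto gFg^{-1}$ norm continuous without changing the module or the class.) We denote the group by $KK^G_H(A,B)$. The Kasparov product \cite{Ka} is constructed on the tensor product of the modules, and is unique up to operator homotopy. It therefore gives products
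\[
KK^G_H(A,B)\times KK^G_{H'}(B,C)\to KK^G_{H\ot H'}(A,C).
\]

An action $\alpha$ is {\em equivariantly $\OI$-stable} if it is cocycle conjugate to $\alpha\ot\id_{\OI}$. Its pair is then $\OI$-stable, and this is all we use.

\st{3.2.3 Theorem.}
Let $\alpha$ and $\beta$ be actions of $G$ on separable $C^*$-algebras $A$ and $B$ which are equivariantly $\OI$-stable, or just have $\OI$-stable pairs. Let $H,H'$ be weakly inverse equivariant correspondences. Let $\kappa\in KK^G_H(A,B)$ and $\lambda\in KK^G_{H'}(B,A)$ satisfy $\kappa\ot\lambda=1$ in $KK^G_A(A,A)$ and $\lambda\ot\kappa=1$ in $KK^G_B(B,B)$. Assume either that $A$ and $B$ are stable, or that they are unital and $\kappa_*[1_A]=[1_B]$ in $K_0(B)$. Then $\kappa$ is the class of a cocycle conjugacy.

\pf
In the stable case, choose $\ph$ and $\psi$ by Proposition 3.2.2 (1). Their composites represent the two Kasparov products. So $\kappa$ is the class of an isomorphism of pairs whose correspondence is weakly contained in $H$. By Lemma 1.3.3, this is a cocycle conjugacy.

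In the unital case, transport the data to $A\ot K$ and $B\ot K$ by the standard Morita equivalences. The stable case shows that $\kappa$ is represented by an equivariant imprimitivity bimodule $E$ from $A$ to $B$. As a Hilbert module, $E\cong pB^n$ for a full projection $p$ with $pM_n(B)p\cong A$ and $[p]=[1_B]$. Both $p$ and $1_B$ are properly infinite, so they are equivalent by Cuntz's theorem. Thus $E\cong B_\ph$ for an isomorphism $\ph:A\to B$. \QED

Conversely, a cocycle conjugacy and its inverse supply such data $H,H',\kappa,\lambda$. When the $KK$-groups vanish, only the correspondences remain.

\st{3.2.4 Corollary.}
Let $\alpha,\beta$ be any actions of $G$ on separable $C^*$-algebras $A,B$. Then $\alpha\ot\id_{\OT\ot K}$ and $\beta\ot\id_{\OT\ot K}$ are cocycle conjugate if and only if there are weakly inverse equivariant correspondences between $A$ and $B$.

\pf
By Example 1.1.6, the second condition is unchanged if we replace $A$ and $B$ by their tensor products with $\OT\ot K$. Do so. The identity of $\OT$ is homotopic to $c\mapsto s_1cs_1^*+s_2cs_2^*$ through unital endomorphisms. Their correspondences are weakly contained in $\OT$ by Theorem 1.1.5 (2). Hence $1=1+1$ in $KK^G_A(A,A)$, and likewise for $B$. Apply the theorem with $\kappa=0$ and $\lambda=0$. The converse is clear. \QED

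\section{Amenable actions on nuclear $C^*$-algebras}

We now construct weakly inverse correspondences and identify the groups $KK_H$. The three subsections treat locally compact groups, discrete groups, and tensor categories.

\subsection{Locally compact groups and ideal-related $KK$-theory}

An action $\alpha$ of $G$ on $A$ is {\em amenable} if and only if there is a net $\zeta_i\in C_c(G,A)$, contractive in $L^2(G,A)$, such that $\ip{\zeta_i}{\zeta_i}\to1$ strictly, $\|a\zeta_i-\zeta_ia\|\to0$, and $\|(g\zeta_i-\zeta_i)a\|\to0$ uniformly on compact subsets of $G$, for all $a\in A$ \cite{OS}. Using the vectors $\zeta_ib$, for $b\in A$, we see that amenability implies
\begin{equation}\label{am}
A\prec L^2(G,A).
\end{equation}

The action is {\em isometrically shift-absorbing} if there is an equivariant linear map $s:L^2(G)^\infty\to F(A)$ with $s(f)^*s(f')=\ip{f}{f'}1$, whose values are represented by sequences on which $G$ acts equicontinuously. For $G\neq\{1\}$ this agrees with the definition in \cite{GS}, by Proposition 3.8 there. For $G=\{1\}$ it is $\OI$-stability. Replacing the vectors $f\ot b$ by $s(f)_nb$, we see that it implies
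\begin{equation}\label{isa}
L^2(G,A)^\infty\sq A.
\end{equation}

For a nonequivariant correspondence $E$ from $A$ to $B$, let $\Ind E$ be the equivariant correspondence obtained by completing $C_c(G,E)$ with
\[
\ip{\xi}{\eta}=\int_G\beta_h(\ip{\xi(h)}{\eta(h)})\,dh,\qquad
(a\xi b)(h)=\alpha_h^{-1}(a)\xi(h)\beta_h^{-1}(b),\qquad (g\xi)(h)=\xi(g^{-1}h).
\]
In particular $\Ind A\cong L^2(G,A)$.

\st{4.1.1 Lemma.}
(1) If $E\prec Z$ nonequivariantly, then $\Ind E\prec\Ind Z$ equivariantly.

(2) If $Y$ is equivariant, then $Y\ot\Ind E\cong\Ind(Y\ot E)$.

(3) Nonequivariantly, $E\prec\Ind E$.

\pf
For (1), apply an asymptotic embedding of $E$ in $Z^\infty$ pointwise to functions in $C_c(G,E)$. The convergence in (\ref{emb}) is uniform on compact sets of vectors and algebra elements. For (2), send $\zeta\ot\xi$ to $h\mapsto h^{-1}\zeta\ot\xi(h)$. For (3), use the functions $h\mapsto f(h)\xi$, with $f$ a unit vector in $L^2(G)$ supported near $1$. \QED

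\st{4.1.2 Definition.}
Suppose $\Prim(A)$ and $\Prim(B)$ are equivariantly identified with a $G$-space $X$. Let $A(U)$ and $B(U)$ be the ideals associated with an open set $U\subset X$. A correspondence $E$ is {\em over $X$} if $\ip{\xi}{a\eta}\in B(U)$ for all $U$, all $a\in A(U)$, and all $\xi,\eta\in E$. The group $KK^G(X;A,B)$ consists of the equivariant Kasparov bimodules over $X$, modulo homotopies over $X$.

\medskip
As usual, taking the product with the identity shows that nondegenerate left actions suffice here.

\st{4.1.3 Theorem.}
Let $\alpha$ and $\beta$ be amenable isometrically shift-absorbing actions of $G$ on separable nuclear $C^*$-algebras $A$ and $B$. Let $\Prim(A)\cong X\cong\Prim(B)$ equivariantly, and let $\kappa\in KK^G(X;A,B)$ be invertible. Assume either that $A$ and $B$ are stable, or that they are unital and $\kappa_*[1_A]=[1_B]$. Then $\kappa$ is the class of a cocycle conjugacy $\ph$ with $\ph(A(U))=B(U)$ for all open $U\subset X$.

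\pf
Let $Y$ be an equivariant correspondence over $X$ from $A$ to $A$. Nonequivariantly $Y\prec A$, by Theorem 1.1.5 (2). So (\ref{am}) and Lemma 4.1.1 give
\[
Y=Y\ot A\prec Y\ot\Ind A\cong\Ind Y\prec\Ind A .
\]
By (\ref{isa}), $Y\sq A$ equivariantly. Taking $Y=A\oplus A$ shows that the pair of $\alpha$ is $\OI$-stable. The same statements hold for $B$.

Let $D=\OT\ot K$. Every homeomorphism between the primitive ideal spaces of separable nuclear stable $\OT$-stable algebras is induced by an isomorphism (\cite{Kr}, \cite{Ga1}). So $A\ot D\cong B\ot D$ over $X$, nonequivariantly. Composing with the correspondences of Example 1.1.6, we get nonequivariant weakly inverse correspondences $E,E'$ over $X$ between $A$ and $B$.

Put $H=\Ind E$ and $H'=\Ind E'$. These are over $X$, because the identifications with $X$ are equivariant. Thus $H\ot H'\prec A$ by the first paragraph. On the other hand,
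\[
A\prec\Ind A\prec\Ind(E\ot E')\prec\Ind(H\ot E')\cong H\ot H'.
\]
By symmetry, $H$ and $H'$ are weakly inverse.

Every equivariant correspondence $Z$ over $X$ from $A$ to $B$ satisfies
\[
Z=Z\ot B\prec(Z\ot H')\ot H\prec A\ot H=H.
\]
Conversely, anything weakly contained in $H$ is over $X$. Hence $KK^G_H(A,B)=KK^G(X;A,B)$, and similarly for the other three groups in Theorem 3.2.3. That theorem gives a cocycle conjugacy $\ph$ with class $\kappa$ and $B_\ph\prec H$. In particular, $\ph(A(U))\subset B(U)$.

For equality we may assume the algebras are stable. Then $\ph$ was constructed as a limit of unitary conjugates of a morphism whose correspondence is weakly equivalent to $H$. So $\ph(A(U))$ is the ideal generated by $\ip{H}{A(U)H}$. This contains $B(U)$, since $H'$ is over $X$ and $B\prec H'\ot H$. \QED

\subsection{Discrete groups}

For discrete groups, we derive isometric shift-absorption from outerness. The case of Kirchberg algebras is in \cite{GS}. Related separation properties are studied in \cite{KS}. We use the theorem of Olesen and Pedersen that an automorphism $\theta$ of a separable $C^*$-algebra is properly outer if and only if the irreducible representations $\pi$ inequivalent to $\pi\circ\theta$ are jointly faithful (\cite{OP}, Theorem 6.6). We also use excision \cite{AAP}: for a pure state $\omega$ there is a net of positive elements $h$ of norm one with $\|hbh-\omega(b)h^2\|\to0$ for all $b$.

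\st{4.2.1 Proposition.}
Let $\alpha$ be an action of a countable discrete group $G$ on a separable nuclear $\OI$-stable $C^*$-algebra $A$. Suppose that, for each $g\ne1$ and each $\alpha_g$-invariant ideal $I\ne A$, the automorphism of $A/I$ induced by $\alpha_g$ is properly outer. Then $\alpha$ is isometrically shift-absorbing.

\pf
Fix $\theta=\alpha_g$ with $g\ne1$, and a nonempty finite set $\cF\subset A$. Call $(d,P)$ {\em admissible} if
\begin{equation}\label{adm}
\begin{pmatrix}P&d^*a\theta(d)\\ \theta(d)^*a^*d&P\end{pmatrix}\ge0\qquad(a\in\cF).
\end{equation}
Let $\Gamma\subset A^{\cF}\oplus A$ be the convex cone generated by the tuples $((d^*ad)_{a\in\cF},P)$ with $(d,P)$ admissible. We claim that $((a)_{a\in\cF},0)$ is in the closure of $\Gamma$.

By the Hahn--Banach theorem we may use the weak* closure over $N=A^{**}$. This closure contains the tuples of admissible pairs in $N$. Indeed, approximate such a pair by a bounded strong* convergent net from $A$. The negative parts $Q^a$ of the resulting matrices (\ref{adm}) tend strongly to $0$, and adding $2\sum_a(Q^a_{11}+Q^a_{22})$ to $P$ restores admissibility.

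By a maximality argument, it now suffices to prove the following. Given $\delta>0$ and a nonzero central projection $z_0\in N$, there are a nonzero central projection $z\le z_0$ and admissible pairs $(d_i,P_i)$ in $Nz$ such that, with weak* convergent sums,
\begin{equation}\label{loc}
\Big\|\sum_id_i^*ad_i-az\Big\|<\delta\quad(a\in\cF)\qquad\mbox{and}\qquad\Big\|\sum_iP_i\Big\|<\delta .
\end{equation}

If some nonzero central projection $z\le z_0$ has $z\theta(z)=0$, use the single pair $(z,0)$. Otherwise, consideration of $z-z\theta^{\pm1}(z)$ shows that $\theta$ fixes every central projection $z\le z_0$. Choose a character $\chi$ of the center of $N$ with $\chi(z_0)=1$, and let $J\subset N$ be the norm closed ideal generated by $\ker\chi$. It is $\theta$-invariant, and $\|m+J\|$ is the infimum of $\|mz\|$ over the central projections $z$ with $\chi(z)=1$. Put $I=A\cap J$. If $I=A$, the empty family satisfies (\ref{loc}) for a suitable $z$.

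Assume $I\ne A$. By Theorem 1.1.5 (1), there is a map (\ref{nuc}) on $A/I$ within $\delta/2$ of the identity on the image of $\cF$, in which each $\omega_k$ is a pure state inequivalent to $\omega_k'=\omega_k\circ\theta^{-1}$. Lift the $y_{kj}$ and $c_{kj}$ to $A$. By Kadison's transitivity theorem, $A/I=L^*+L'$, where $L$ and $L'$ are the left kernels of $\omega_k$ and $\omega_k'$. A net $h$ excising $\omega_k$ therefore also satisfies $\|hb\theta(h)\|\to0$ for every $b\in A/I$.

Lift a late term of this net to a positive contraction in $A$, and let $p_k\in N$ be its spectral projection for $[\frac12,1]$. Then $p_k\notin J$, so $\chi$ is $1$ on the central support of $p_k$. Given $\ep>0$, we can thus choose the $p_k$, and a nonzero central projection $z\le z_0$ below all their central supports, so that the matrices
\[
\big(zp_k[y_{ki}^*ay_{kj}-\omega_k(y_{ki}^*ay_{kj})]p_k\big)_{i,j}
\qquad\mbox{and}\qquad
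\big(zp_ky_{ki}^*a\theta(y_{kj}p_k)\big)_{i,j}
\]
have norm less than $\ep$, for all $k$ and all $a\in\cF$. Choose partial isometries $w_{kl}\in p_kNz$ with $\sum_lw_{kl}^*w_{kl}=z$. Put
\[
d_{kl}=\sum_jy_{kj}w_{kl}c_{kj},\qquad
q_{kl}=\sum_jc_{kj}^*w_{kl}^*w_{kl}c_{kj},\qquad
P_{kl}=\ep\,(q_{kl}+\theta(q_{kl})).
\]
The second matrix estimate makes $(d_{kl},P_{kl})$ admissible. With $C=\sum_{k,j}\|c_{kj}\|^2$, we have $\|\sum P_{kl}\|\le2C\ep$. The first estimate gives $\|\sum d_{kl}^*ad_{kl}-az\|\le\delta/2+(C+1)\ep$, after shrinking $z$ while keeping $\chi(z)=1$. For small $\ep$ this is (\ref{loc}), and the claim is proved.

So for any $\delta>0$ there are admissible pairs $(d_1,P_1),\dots,(d_n,P_n)$ in $A$ satisfying (\ref{loc}) with $z=1$. We next find isometries $s_1,\dots,s_n\in F(A)$ with $s_i^*s_j=s_i^*\theta(s_j)=0$ for $i\ne j$. Start with any isometries with orthogonal ranges, and treat the ordered pairs $i\ne j$ in turn. By $\OI$-stability and reindexing, there are isometries $r_1,r_2\in F(A)$ with orthogonal ranges which, together with their adjoints, commute with $s_i^*\theta(s_j)$. Replace $s_i$ by $s_ir_1$ and $s_j$ by $s_j\theta^{-1}(r_2)$. This gives the new relation and preserves the earlier ones.

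Use representatives of the $s_i$ to form $d=\sum_is_id_i$ in $\ell^\infty(A)/c_0(A)$. Then
\[
d^*ad=\sum_id_i^*ad_i\qquad\mbox{and}\qquad d^*a\theta(d)=\sum_is_i^*d_i^*a\theta(d_i)\theta(s_i).
\]
Conjugating (\ref{adm}) by $\mathrm{diag}(s_i,\theta(s_i))$ and summing gives $\|d^*a\theta(d)\|\le\|\sum P_i\|<\delta$. Taking a late term of a representing sequence, we obtain $d\in A$ with
\[
\|d^*ad-a\|<\delta\qquad\mbox{and}\qquad\|d^*a\theta(d)\|<\delta\qquad(a\in\cF).
\]
We can take $d$ to be a contraction. To do so, fix $e$ in an approximate identity, apply this result to $\{e^2\}\cup e\cF e\cup e\cF\theta(e)$, and rescale $ed$.

Since $(dd')^*a\alpha_h(dd')=(d')^*[d^*a\alpha_h(d)]\alpha_h(d')$, products of successively chosen contractions handle any finite set of nontrivial group elements. We obtain contractions $d_n$ with $d_n^*a\alpha_g(d_n)\to\delta_{g,1}a$ for all $a$ and $g$. They define an isometry $s\in F(A)$ with $s^*\alpha_g(s)=0$ for $g\ne1$. Let $r_1,r_2,\ldots\in F(A)$ be isometries with orthogonal ranges. The isometries $\alpha_g(sr_k)$ give the required map on $\ell^2(G)^\infty$. \QED

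Combining this proposition with Theorem 4.1.3, we get:

\st{4.2.2 Theorem.}
Let $G$ be countable and discrete. Let $\alpha$ and $\beta$ be amenable actions on separable nuclear $\OI$-stable $C^*$-algebras $A$ and $B$, both satisfying the outerness hypothesis of Proposition 4.2.1. Let $\Prim(A)\cong X\cong\Prim(B)$ equivariantly. If $A$ and $B$ are stable, every invertible $\kappa\in KK^G(X;A,B)$ is the class of a cocycle conjugacy. The same holds if they are unital and $\kappa_*[1_A]=[1_B]$.

\subsection{Unitary tensor categories}

We use the proof of Theorem 4.1.3 again, after establishing the analogs of Lemma 4.1.1 and (\ref{isa}). An action of $\cC$ is {\em outer} if the functor $\alpha$ is fully faithful. We write $xy$ for $x\ot y$, and $1_x$ for the identity of $\alpha_x$ or $\beta_x$. Let $d_x$ be the dimension of $x$, and let $\bar R_x:\mathbf 1\to x\bar x$ come from a standard solution of the conjugate equations, so that $\bar R_x^*\bar R_x=d_x$.

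For $f:\mathbf 1\to\bar xwy$, put
\[
f_l=(1_x\ot f^*)(\bar R_x\ot1_{wy}):wy\to x,\qquad
f_r=(1_{\bar xw}\ot\bar R_y^*)(f\ot1_{\bar y}):\bar y\to\bar xw .
\]
For a nonequivariant correspondence $E$, let $\Ind E=\bigoplus_y\alpha_y\ot E\ot\beta_{\bar y}$, summed over the irreducible objects. Define $v_w$ on it to have $(x,y)$ block
\begin{equation}\label{reg}
(d_xd_y)^{1/2}\sum_ff_l\ot1_E\ot f_r,
\end{equation}
where $f$ runs through an orthonormal basis of $\mathrm{Hom}(\mathbf 1,\bar xwy)$. This is the regular unitary half-braiding of \cite{NY}, Section 3. The verification of its properties does not involve the middle factor, so $\Ind E$ is an equivariant correspondence.

\st{4.3.1 Definition.}
An action of $\cC$ on $A$ is {\em amenable} if $A\prec\Ind A$ equivariantly.

\medskip
Every action of an amenable category is amenable. Indeed, amenability of $\cC$ provides finitely supported unit vectors $c=(c_x)$ for which the numbers
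\[
m_c(w)=d_w^{-1}\sum_{x,y}\overline{c_x}\,c_y\dim\mathrm{Hom}(x,wy)
\]
tend to $1$ for each irreducible $w$ \cite{HI}. The bimodule map $V=\sum_yc_yd_y^{-1/2}\bar R_y:A\to\Ind A$ is an isometry. For $f$ in (\ref{reg}), the morphism $(\bar R_x^*\ot1_w)(f_l\ot f_r)(1_w\ot\bar R_y)$ is the partial trace over $y$ of $f_l^*f_l$. Since $f_l^*f_l$ has trace $1$, this is $d_w^{-1}1_w$. Thus $(V^*\ot1_w)v_w(1_w\ot V)=m_c(w)1_w$, and the isometries $V$ are approximately equivariant.

In the next two lemmas, $A$ is a stable Kirchberg algebra. For $x\neq0$, the Hilbert module $\alpha_x$ is full, and is isomorphic to its infinite multiple because the stable algebra $A$ acts on it nondegenerately. So it is isomorphic to $A$, and $\alpha_x\cong A_{\rho_x}$ for a nondegenerate endomorphism $\rho_x$. Then $\alpha_x\ot E$ is $E$ with its left action composed with $\rho_x$.

Let $M_\infty(E,Z)$ be defined as in 2.1.1 for the underlying nonequivariant correspondences, with sequences in place of paths. For $S\in M_\infty(E,Z)$, the same sequence defines $1_x\ot S\in M_\infty(\alpha_x\ot E,\alpha_x\ot Z)$, and $S\ot1_x$ is defined termwise. Modulo null sequences, $S$ commutes with the multipliers of $A$. These include the tensorators and the images of the morphisms of $\cC$. So the usual rules for tensor products of morphisms hold in $M_\infty$.

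If $Z$ is equivariant, call $S\in M_\infty(E,Z)$ {\em wandering} if $(S^*\ot1_x)v_x(1_x\ot S)=0$ for every irreducible $x\not\cong\mathbf 1$. This property is preserved when $S$ is multiplied on the right by any element of $M_\infty$.

\st{4.3.2 Lemma.}
If $S\in M_\infty(E,Z)$ is wandering and $S_n^*S_n\to1$ strongly, then $\Ind E\sq Z$. Moreover, Lemma 4.1.1 holds for actions of $\cC$.

\pf
By naturality, for any object $u$,
\[
(S^*\ot1_u)v_u(1_u\ot S)=\sum_ff^*\ot S^*S\ot f,
\]
where $f$ runs through an orthonormal basis of $\mathrm{Hom}(\mathbf 1,u)$. For irreducible $y$, define
\[
J_y=d_y^{1/2}(1_Z\ot\bar R_y^*)(v_y\ot1_{\bar y})(1_y\ot S\ot1_{\bar y})\in M_\infty(\alpha_y\ot E\ot\beta_{\bar y},Z).
\]
Naturality and multiplicativity of $v$ give
\begin{align*}
v_w(1_w\ot J_y)&=d_y^{1/2}(1_Z\ot1_w\ot\bar R_y^*)\big(v_{wy}(1_{wy}\ot S)\ot1_{\bar y}\big),\\
(J_x^*\ot1_u)v_u&=d_x^{1/2}\big(1_x\ot(S^*\ot1_{\bar xu})v_{\bar xu}\big)(\bar R_x\ot1_u\ot1_Z).
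\end{align*}
Take $u=wy$, and apply the first formula of the proof to $\bar xwy$. We get
\begin{equation}\label{wand}
(J_x^*\ot1_w)v_w(1_w\ot J_y)=(d_xd_y)^{1/2}\sum_ff_l\ot S^*S\ot f_r .
\end{equation}

Choose representing sequences, and define $J^{(n)}=\sum_yJ_{y,n}$ on the algebraic direct sum in $\Ind E$. The case $w=\mathbf 1$ of (\ref{wand}) shows that $J^{(n)}$ asymptotically preserves inner products. For general $w$, comparison with (\ref{reg}) gives
\[
\ip{(J^{(n)}\ot1)\zeta}{v_w(\eta\ot J^{(n)}\xi)}\to\ip{\zeta}{v_w(\eta\ot\xi)}
\]
for $\eta\in\alpha_w$ and finitely supported $\xi,\zeta$. Taking $\zeta=v_w(\eta\ot\xi)$ shows that $v_w(\eta\ot J^{(n)}\xi)-(J^{(n)}\ot1)v_w(\eta\ot\xi)\to0$. Thus $J^{(n)}$ asymptotically intertwines $A$ and the unitaries $v_w$, and hence $\cA$. It follows that $\Ind E\sq Z$.

The summand $y=\mathbf 1$ of $\Ind E$ is $E$, which proves Lemma 4.1.1 (3). Its inclusion is wandering by (\ref{reg}). If $E\prec Z$ nonequivariantly, apply Lemma 2.1.2 (1) to a quasicentral approximate identity to get $S\in M_\infty(E,Z^\infty)$ with $S_n^*S_n\to1$ strongly. Composing with the inclusion of $Z^\infty$ in $(\Ind Z)^\infty$ proves (1). For (2), use the unitary $\bigoplus_yv_y^Y\ot1$ from $\Ind(Y\ot E)$ to $Y\ot\Ind E$. It is equivariant by naturality and multiplicativity of $v^Y$. \QED

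\st{4.3.3 Lemma.}
If $\alpha$ is an outer action of $\cC$ on a stable Kirchberg algebra $A$, then $(\Ind A)^\infty\sq A$.

\pf
For irreducible $x\not\cong\mathbf 1$, the endomorphism $\rho_x$ is irreducible, has finite index \cite{KPW}, and is not inner. Such an endomorphism of a Kirchberg algebra is properly outer: for each $b\in A$, every nonzero hereditary subalgebra contains positive elements $h$ of norm one with $\|\rho_x(h)bh\|$ arbitrarily small. This is due to Kishimoto \cite{Ks} for automorphisms and to Izumi \cite{Iz} in general; see also \cite{HM}.

Fix a finite set $\cF\subset A$ and finitely many such $x$. Approximate $\id_A$ on $\cF$ by a map (\ref{nuc}) in which all the $\omega_k$ equal one pure state $\omega$. Use excision, and then proper outerness repeatedly, passing each time to a nonzero projection in the hereditary subalgebra generated by $(h-\frac12)_+$. We obtain a nonzero projection $p\in A$ for which all the elements
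\[
p\,[y_{ki}^*ay_{lj}-\omega(y_{ki}^*ay_{lj})]\,p\qquad\mbox{and}\qquad\rho_x(py_{ki}^*)\,ay_{lj}p\qquad(a\in\cF)
\]
are as small as we please. Take a projection $q\in A$ with each $qc_{kj}$ close to $c_{kj}$. By pure infiniteness there are $w_k\in pA$ with $w_k^*w_l=\delta_{kl}q$. Put $s=\sum_{k,j}y_{kj}w_kc_{kj}$. Then, for $a\in\cF$, the element $s^*as$ is close to $a$ and $\rho_x(s)^*as$ is small. As in the proof of Proposition 4.2.1, we can arrange that $s$ is a contraction.

A sequence of such elements defines a wandering isometry $s\in M_\infty(A,A)$. Since $A\cong A\ot\OI$ \cite{KP}, Corollary 2.1.3 (1) gives $S\in M_\infty(A^\infty,A)$ with $S_n^*S_n\to1$ strongly. Apply Lemma 4.3.2 to $sS$. \QED

The group $KK^{\cC}(A,B)$ of \cite{AKK} consists of the homotopy classes of equivariant Kasparov bimodules. It is proved there that the Kasparov product makes these groups the morphisms of a category, in which correspondences with compact left action compose by tensor product. Once again, the product with the identity reduces cycles and homotopies to nondegenerate ones.

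\st{4.3.4 Theorem.}
Let $\alpha$ and $\beta$ be outer actions of $\cC$ on Kirchberg algebras $A$ and $B$. Assume that both actions are amenable, as is automatic if $\cC$ is amenable. If $A$ and $B$ are stable, every invertible $\kappa\in KK^{\cC}(A,B)$ is the class of a cocycle conjugacy. The same holds if they are unital and $\kappa_*[1_A]=[1_B]$.

\pf
Assume first that $A$ and $B$ are stable. Let $Y$ be any equivariant correspondence from $A$ to $A$. Since $A$ is simple and nuclear, $Y\prec A$ nonequivariantly. Amenability and Lemma 4.3.2 give $Y\prec Y\ot\Ind A\cong\Ind Y\prec\Ind A$. So $Y\sq A$ by Lemma 4.3.3. In particular, $\bA$ is $\OI$-stable. The same applies to $B$.

Represent $A$ and $B$ faithfully on $\cH_A$ and $\cH_B$. By Theorem 1.1.5, $E=\cH_A\ot B$ and $E'=\cH_B\ot A$ are nonequivariantly weakly inverse. The computations in the proof of Theorem 4.1.3 now show that $H=\Ind E$ and $H'=\Ind E'$ are weakly inverse, and that every equivariant correspondence from $A$ to $B$ is weakly contained in $H$. By Lemma 1.3.3, $KK_H(\bA,\bB)=KK^{\cC}(A,B)$, and similarly for $H'$, $A$, and $B$.

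Apply Proposition 3.2.2 to $\kappa$ and $\kappa^{-1}$. The resulting isomorphism is a cocycle conjugacy by Lemma 1.3.3. Outerness and amenability are unaffected by tensoring with $K$, so the unital case follows as in Theorem 3.2.3. \QED

\end{document}
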